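\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
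\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\coh}{coh}

\begin{document}

\title[Smooth and proper dg categories on open varieties]{Geometric realization of smooth and proper dg categories on quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every smooth and proper dg category over a field of characteristic zero is a full subcategory of the bounded derived category of coherent sheaves on a smooth quasi-projective variety. The variety is an iterated projective bundle over a rational surface, and this surface does not depend on the category. This solves the quasi-projective form of Orlov's problem on geometric realization of noncommutative schemes. The proof works over any field that is not algebraic over a finite field.

\smallskip

\noindent{\bf MSC codes:} 14A22, 14F08, 16E45, 18G80

\noindent{\bf Keywords:} Noncommutative schemes, smooth and proper dg algebras, geometric realizations, perfect complexes
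\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The question}
A dg algebra $A$ over a field $k$ is \emph{proper} if its total cohomology is finite dimensional, and it is \emph{smooth} if $A$ is perfect as a bimodule over itself. The categories $\Perf(A)$ of perfect modules over such algebras are the smooth and proper noncommutative schemes. The derived category of a smooth projective variety is of this form (\cite{BVdB}, \cite{TV}), and so is each of its admissible subcategories.

The definition mentions no variety, and one would like to know how far from geometry it can lead. Orlov asked whether there are smooth and proper noncommutative schemes other than the admissible subcategories above (\cite{Or16} Question 4.4). In \cite{Or18} he made this a part of the wider problem of finding \emph{geometric realizations}, i.e.\@ full embeddings of a given noncommutative scheme into the derived category of an ordinary one.

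\smallskip

Realizations on smooth projective varieties have been constructed for several classes. In \cite{Or16} this was done for categories with a full exceptional collection, for finite dimensional algebras with separable semisimple part, and for gluings of categories that are already realized. Under suitable assumptions on the field, the same is known for finite dimensional dg algebras \cite{Or20}, for proper connective dg algebras \cite{RS}, and for tame smooth projective stacks \cite{BLS}.

The work closest to ours is that of Efimov \cite{Ef}. He regards the class of the diagonal bimodule, taken modulo exterior products of one-sided modules, as an analogue of Wall's finiteness obstruction. He deduces that smooth and proper phantoms embed into categories with full exceptional collections. This obstruction is nonzero already for an elliptic curve.

Each of these results starts from some additional information about $A$. As far as we know, a general smooth and proper dg algebra has not been realized by a perfect complex on any scheme of finite type.

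\smallskip

In this paper we keep the algebra arbitrary and the variety smooth, and we give up completeness of the variety: \emph{is every smooth and proper dg algebra the derived endomorphism algebra of a perfect complex on a smooth quasi-projective variety?}

Open varieties give no obvious advantage here. In characteristic zero a complex with proper support extends by zero to a smooth projective compactification, so such complexes bring nothing new. A complex whose support is not proper usually has infinite dimensional $\Ext$-algebra. We need a complex whose $\Ext$-algebra is finite dimensional and is prescribed in advance, together with all higher products.

\subsection{The answer}
The answer is positive over every field $k$ that is not algebraic over a finite field, in particular in characteristic zero. We construct one smooth rational surface $N$ with the following property (Theorems \ref{Main} and \ref{Embedding}): \emph{for every smooth and proper dg algebra $A$ there are an iterated projective bundle $Y$ over $N$ and a perfect complex $\cG$ on $Y$ with $\REnd_Y(\cG)\simeq A$. Hence $\Perf(A)$ is a full subcategory of $D^b(\coh Y)$.} The variety $Y$ is not projective, and this subcategory need not be admissible. Thus we do not decide Orlov's question in its original projective form.

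\smallskip

The reason for passing to open varieties can be seen in linear algebra. Let $e$ be an idempotent endomorphism of a vector space $P$. Suppose that we want to obtain ${\rm Im}(e)$, but we may only take cones, not direct summands. On the projective line with coordinates $(x_0:x_1)$ we have the morphism
\[
x_0(1-e)+x_1e\colon P\otimes\cO(-1)\longrightarrow P\otimes\cO .
\]
Its cone consists of two skyscrapers: ${\rm Im}(e)$ at $x=x_1/x_0=0$, and ${\rm Im}(1-e)$ at $x=\infty$. Taking global sections we get $P$ back. Over the affine line the second skyscraper is absent, and
\begin{equation}\label{Pencil}
\Cone\big((1-e)+xe\colon P[x]\longrightarrow P[x]\big)\simeq{\rm Im}(e).
\end{equation}
The left hand side of (\ref{Pencil}) makes sense for any endomorphism $e$. Therefore it can be lifted to a category where $e$ has a lift but the relation $e^2=e$ fails. The operator $(1-e)+xe$ is the one of Bass, Heller and Swan \cite{BHS}, and using it in this way is an algebraic version of Mather's trick \cite{Ma}.

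The drawback of $\Aff^1$ is that it has functions: pulling an object back to a product with $\Aff^1$ tensors its endomorphisms with $k[x]$. For this reason we place $\Aff^1$, as a closed curve, in a surface $N$ with $\RG(N,\cO_N)=k$. On $N$ the point at infinity is still missing, but pullbacks acquire no new endomorphisms.

\medskip

Smoothness of $A$ says that the diagonal bimodule is the image of an idempotent on a finite complex of free bimodules. We apply (\ref{Pencil}) to this idempotent. The resulting complex involves only finitely many elements of $A$, and we lift it to a finite directed category, which we realize on a smooth projective variety $M$. The idea of lifting the diagonal to a directed category is Efimov's \cite{Ef}. The role of the affine line is to remove the obstruction to doing so.

At this point we have two perfect complexes on $M$, each with an action of $A$ and, in general, with too many endomorphisms. We also have a kernel on $M\times M\times N$ that pairs them to exactly $A$. Out of this kernel we make a second one, such that after gluing along it all the extra endomorphisms cancel.

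\subsection*{Contents of the paper}
Section \ref{Varieties} contains the geometry. In Section \ref{Surface} we construct the surface $N$. In Section \ref{LineBundle} we write any perfect complex as the direct image of a shifted line bundle (Proposition \ref{Push}), which is our only tool for gluing.

\smallskip

In Sections \ref{Idempotent} and \ref{Directed} we write the diagonal of $A$ as a finite complex over $k[x]$ and lift it to a directed category. In Section \ref{ToVariety} this lift becomes a perfect complex on $M\times M\times N$ (Proposition \ref{Diagonal}).

\smallskip

In Section \ref{Cancel} we construct the gluing kernel and prove the cancellation (Proposition \ref{Exact}). In Section \ref{TheCone} we deduce the theorems.

\subsection*{Terminology and notation}
\begin{itemize}
\item The field $k$ is not algebraic over a finite field. Equivalently, there is $q\in k^\times$ that is not a root of unity. We fix such a $q$.
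\item All varieties are smooth, quasi-projective and geometrically connected. We write $D(X)$ for the dg enhanced derived category of quasi-coherent sheaves, and $\Perf(X)=D^b(\coh X)$. All functors are derived, $\cM^\vee$ is the dual of a perfect complex $\cM$, and $\Fib=\Cone[-1]$.
\item A variety $X$ is \emph{acyclic} if $\RG(X,\cO_X)=k$. A \emph{tower} is a composite $\pi\colon X'\to X$ of projectivizations of vector bundles. For a tower $\pi_*\cO_{X'}=\cO_X$, so $\pi^*$ is fully faithful.
\item A dg category $C$ is \emph{directed} if its objects are $1,\ldots,n$, each complex $C(i,j)$ of morphisms from $i$ to $j$ has finite total dimension, $C(i,i)=k$, and $C(i,j)=0$ for $i>j$.
\item Let $C$ be a dg algebra or a small dg category. A \emph{left $C$-module on $X$} is a sheaf of dg $C\otimes\cO_X$-modules with quasi-coherent cohomology, considered in the derived category of such sheaves. Equivalently, it is a quasi-functor $C\to D(X)$. Right modules are contravariant. We call a module \emph{$\cO$-perfect} if its underlying complexes are in $\Perf(X)$. Duality exchanges left and right $\cO$-perfect modules.
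\item Tensor products over $C$ are computed by the bar construction. They commute with inverse images, direct images and tensor products over $\cO$, since these functors preserve homotopy colimits.
\item We write $A^e=A\otimes A^{\rm op}$, and $D(A^e)$ is the derived category of $A$-bimodules.
\end{itemize}

We use the following standard facts.
\begin{itemize}
\item[(F1)] If $C$ is a directed category or a smooth dg algebra, and $\cM$, $\cN$ are $\cO$-perfect right and left $C$-modules on $X$, then $\cM\otimes_C\cN$ is perfect. In the first case the normalized bar construction has finitely many terms. In the second case $\cM\otimes_CP\otimes_C\cN$ is perfect for the free bimodule $P$ of rank one, hence for every perfect bimodule, hence for $P=C$.
\item[(F2)] If $\cM$, $\cN$ are left $A$-modules on $X$, morphisms of $A$-modules $\cM\to\cN$ correspond to elements of $\Hom_{D(A^e)}(A,\RHom_X(\cM,\cN))$. The underlying morphism of complexes is the image of $1\in A$.
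\item[(F3)] A perfect dg module is, in the derived category, a direct summand of a finitely generated semi-free one (\cite{Ke} \S5).
\item[(F4)] If $\cG$ is an $\cO$-perfect left $A$-module on $X$ and the action $A\to\REnd_X(\cG)$ is a quasi-isomorphism, then $-\otimes_A\cG\colon D(A)\to D(X)$ is fully faithful (\cite{Ke} \S4.2).
\end{itemize}

\section{Building the varieties}\label{Varieties}

\subsection{Removing a curve without creating cohomology}\label{Surface}
We use a classical surface: the plane blown up at nine points of a cubic, chosen so that the strict transform of the cubic has non-torsion normal bundle. Since we need it over an arbitrary field $k$ as above, we give explicit equations.

Let $\Gamma\subset\PP^2$ be the cubic $y_0y_1y_2=y_0^3-y_1^3$. Its normalization is
\[
\PP^1\longrightarrow\Gamma,\qquad t\longmapsto(t:t^2:1-t^3).
\]
This map sends $t=0$ and $t=\infty$ to the node $(0:0:1)$, and it identifies $\Spec k[t,t^{-1}]$ with the smooth part of $\Gamma$. For $1\leq i\leq 9$ let $o_i\in\Gamma$ be the point $t=q^i$. These nine points are distinct. Let $\ov N$ be the blow-up of $\PP^2$ at $o_1,\ldots,o_9$, let $\Delta\subset\ov N$ be the strict transform of $\Gamma$, and define
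\[
N:=\ov N\setminus\Delta.
\]

\begin{proposition}\label{Acyclic}
The surface $N$ is acyclic, and there is a closed embedding $\iota\colon\Aff^1\to N$.
\end{proposition}
\begin{proof}
The exceptional curve over $o_1$ meets $\Delta$ in a single $k$-point. Removing this point we obtain $\iota$.

Let $m\geq 1$. Under the isomorphism $\Delta\cong\Gamma$ we have
\[
\cO_\Delta(m\Delta)\cong\cO_\Gamma(3m)(-mo_1-\ldots-mo_9).
\]
A section $\sigma$ of $\cO_\Gamma(3m)$ pulls back to a polynomial $f(t)$ of degree $\leq 9m$. If $\sigma$ vanishes to order $m$ at every $o_i$, then $f=c\prod_i(t-q^i)^m$ with $c\in k$. The function $\sigma/y_2^{3m}$ is regular at the node, so $f(t)/(1-t^3)^{3m}$ has equal values at $0$ and $\infty$. This reads
\[
(-1)^mc\,q^{45m}=(-1)^mc,
\]
and hence $c=0$. Thus $\cO_\Delta(m\Delta)$ has no sections. It has degree $0$ on a curve of arithmetic genus $1$, so its $H^1$ vanishes as well.

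It follows that all the maps
\[
k=\RG(\ov N,\cO)\longrightarrow\RG(\ov N,\cO(\Delta))\longrightarrow\RG(\ov N,\cO(2\Delta))\longrightarrow\ldots
\]
are quasi-isomorphisms. Their colimit is $\RG(N,\cO_N)$.
\end{proof}

\subsection{Replacing a complex with a line bundle}\label{LineBundle}
A vector bundle is the direct image of $\cO(1)$ on its projectivization. We extend this to complexes. The construction is a variant of the one used by Orlov for exceptional collections (\cite{Or16} \S5), arranged so that the base need not be projective.

\begin{proposition}\label{Push}
Let $X$ be a variety and let $\cM\in\Perf(X)$. There are a tower $\pi\colon X'\to X$ and a shifted line bundle $\cL$ on $X'$ such that
\[
\pi_*\cL\simeq\cM,\qquad\pi_*(\cL^\vee)\simeq 0.
\]
\end{proposition}
\begin{proof}
Represent $\cM$ by a complex of vector bundles in degrees $[a,b]$, and suppose that $b>a$. Let $\cM^{>a}$ be the subcomplex of terms of degree $>a$. Then $\cM$ is the fiber of a morphism $\partial\colon\cM^a[-a]\to\cM^{>a}[1]$. Choose a nonzero morphism $\omega\colon\cO\to\cO(-2)[1]$ on $\PP^1$. It induces an isomorphism on $\RG$. On $X\times\PP^1$ we define
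\[
\cM':=\Fib\big(\partial\boxtimes\omega\colon\cM^a[-a]\boxtimes\cO\longrightarrow\cM^{>a}[1]\boxtimes\cO(-2)[1]\big).
\]
The direct image of $\cM'$ on $X$ is $\Fib(\partial)=\cM$. On the other hand, $\cM'$ is an extension of $\cM^a[-a]\boxtimes\cO$ by $\cM^{>a}[1]\boxtimes\cO(-2)$. Hence it has Tor-amplitude in $[a,b-1]$, and it is represented by a complex of vector bundles in these degrees.

After $b-a$ such steps we have a tower $X_1\to X$ and a vector bundle $\cW_1$ on $X_1$, such that $\cW_1[-a]$ has direct image $\cM$. On $X_2=X_1\times\PP^1$ the bundle
\[
\cW_2:=(\cW_1\boxtimes\cO)\oplus(\cO\boxtimes\cO(-1))^{\oplus 2}
\]
has rank $\geq 2$, and its direct image on $X_1$ is $\cW_1$. Let $X'={\rm Proj}({\rm Sym}\,\cW_2)$. The direct images of $\cO_{X'}(1)$ and $\cO_{X'}(-1)$ on $X_2$ are $\cW_2$ and $0$. We take $\cL=\cO_{X'}(1)[-a]$.
\end{proof}

The next statement is due to Orlov (\cite{Or16} Thm.\@ 5.8). We include its deduction from Proposition \ref{Push}.

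\begin{proposition}\label{Collection}
For every directed category $C$ there are a tower $M\to\Spec k$ and an $\cO$-perfect left $C$-module $\cE=(\cE_1,\ldots,\cE_n)$ on $M$, such that all the maps $C(i,j)\to\RHom_M(\cE_i,\cE_j)$ are quasi-isomorphisms.
\end{proposition}
\begin{proof}
For $n=1$ we take a point. Suppose that $(M',\cE')$ has been constructed for the full subcategory $C'$ on the objects $1,\ldots,n-1$. The complex $\cM=C(-,n)\otimes_{C'}\cE'$ is perfect by (F1), and
\[
\RHom_{M'}(\cE'_i,\cM)\simeq C(-,n)\otimes_{C'}C'(i,-)\simeq C(i,n)
\]
as right $C'$-modules in the variable $i$. Let $\pi\colon M\to M'$ and $\cL$ be given by Proposition \ref{Push} for $\cM$. Put $\cE_i=\pi^*\cE'_i$ for $i<n$, and $\cE_n=\cL$.

By adjunction we have a quasi-isomorphism of right $C'$-modules $C(-,n)\simeq\RHom_M(\pi^*\cE',\cL)$. A morphism between these two modules is exactly what is needed to extend the action of $C'$ to an action of $C$. Finally, $\RHom_M(\cL,\cL)=\RG(M,\cO)=k$, and for $i<n$ we have $\RHom_M(\cL,\cE_i)=\RG(M',\cE'_i\otimes\pi_*(\cL^\vee))=0$.
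\end{proof}

Notice that $M$ is projective and acyclic.

\section{Recovering the diagonal}

From now on $A\neq 0$ is a smooth and proper dg algebra over $k$.

\subsection{Splitting an idempotent over the affine line}\label{Idempotent}
By smoothness and (F3) there are a finitely generated semi-free $A$-bimodule $P$ and a decomposition $P\simeq A\oplus P'$ in $D(A^e)$. Since $P$ is semi-free, the projector onto the summand $A$ is represented by a closed endomorphism $e\colon P\to P$ of degree $0$. Let $x$ be a central variable of degree $0$, and define
\[
Q:=\Cone\big((1-e)+xe\colon P[x]\longrightarrow P[x]\big).
\]
In $D(A^e)$ the object $P[x]$ is a direct sum of copies of $P$, so $P[x]\simeq A[x]\oplus P'[x]$. The morphism $(1-e)+xe$ is multiplication by $x$ on the first summand and the identity on the second. Therefore
\begin{equation}\label{QisA}
Q\simeq A\quad\text{in }D(A^e).
\end{equation}

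At the same time $Q$ is a finitely generated semi-free module over $A^e[x]$, being the cone of a closed morphism between two such modules. Thus it has a homogeneous basis $z_1,\ldots,z_n$ over $A^e[x]$, in which the differential is given by finite sums
\begin{equation}\label{Differential}
dz_j=\sum_{i<j}\sum_\nu x^{r_{ij\nu}}\,a_{ij\nu}\,z_i\,b_{ij\nu},
\end{equation}
where $r_{ij\nu}\geq 0$ and $a_{ij\nu},b_{ij\nu}\in A$ are homogeneous.

\subsection{Passing to a directed category}\label{Directed}
Let $W\subseteq A$ be the span of $1$, of all the elements $a_{ij\nu}$, $b_{ij\nu}$, and of their differentials. It is a finite dimensional subcomplex. Put $W_0=k\cdot 1$, and for $m\geq 1$ let $W_m$ be the span of all products of $m$ elements of $W$. Each $W_m$ is a finite dimensional subcomplex of $A$, and $W\subseteq W_m$ for $m\geq 1$.

We define a directed category $C$ with objects $1,\ldots,n$ by
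\[
C(i,j):=W_{j-i}\ \text{ for }i\leq j,\qquad C(i,j):=0\ \text{ for }i>j.
\]
Composition is the multiplication in $A$. The inclusions $W_m\subseteq A$ give a dg functor $C\to A$, and through it $A$ becomes a left and a right $C$-module.

For two objects $s,t$ of $C$ consider the subspace
\[
\widetilde Q(t,s):=\bigoplus_{j=1}^n k[x]\cdot C(j,s)\,z_j\,C(t,n+1-j)\ \subseteq\ Q.
\]

\begin{proposition}\label{Lift}
These subspaces form a $k[x]$-linear dg $C$-bimodule $\widetilde Q$. It has a finite $k[x]$-linear filtration whose quotients are shifts of the free bimodules $C(j,-)\otimes C(-,n+1-j)\otimes k[x]$, and
\[
A\otimes_C\widetilde Q\otimes_CA\simeq A\quad\text{in }D(A^e).
\]
\end{proposition}
\begin{proof}
Multiplication in $A$ makes $\widetilde Q(t,s)$ covariant in $s$ and contravariant in $t$. For $i<j$ we have
\[
a_{ij\nu}\in W\subseteq C(i,j),\qquad b_{ij\nu}\in W\subseteq C(n+1-j,n+1-i).
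\]
Together with (\ref{Differential}) and the Leibniz rule this shows that each $\widetilde Q(t,s)$ is a subcomplex of $Q$.

As a graded $k[x]$-linear bimodule $\widetilde Q$ is free on the elements $z_j\in\widetilde Q(n+1-j,j)$. By (\ref{Differential}) the sub-bimodules generated by $z_1,\ldots,z_j$ give the required filtration. In particular $\widetilde Q$ is semi-free, so the derived tensor product $A\otimes_C\widetilde Q\otimes_CA$ is the ordinary one. It is free over $A^e[x]$ on $z_1,\ldots,z_n$, with the differential (\ref{Differential}). Hence it equals $Q$, and we apply (\ref{QisA}).
\end{proof}

\subsection{Passing to a variety}\label{ToVariety}
Let $M$ and $\cE$ be given by Proposition \ref{Collection} for the category $C$ above. We define two left $A$-modules on $M$:
\[
\cV_1:=(\cE^\vee\otimes_CA)^\vee,\qquad\cV_2:=A\otimes_C\cE.
\]
They are $\cO$-perfect by (F1), because $A$ is proper. Put
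\[
Z:=M\times M\times N,
\]
and let $p_1,p_2\colon Z\to M$ be the first two projections. For any $\cN\in D(Z)$ we have an $A$-bimodule
\begin{equation}\label{Bracket}
\br{\cN}:=\RHom_Z(p_1^*\cV_1,\,p_2^*\cV_2\otimes\cN)=\RG\big(Z,\,p_2^*\cV_2\otimes\cN\otimes p_1^*\cV_1^\vee\big).
\end{equation}

\begin{proposition}\label{Diagonal}
There is $\cK\in\Perf(Z)$ such that $\br{\cK}\simeq A$ in $D(A^e)$.
\end{proposition}
\begin{proof}
Denote the projections of $M\times M$ also by $p_1$, $p_2$. The complex
\[
\cK_0:=p_2^*\cE^\vee\otimes_C\widetilde Q\otimes_Cp_1^*\cE
\]
is a $k[x]$-module on $M\times M$, i.e.\@ an object of $D(M\times M\times\Aff^1)$. By Proposition \ref{Lift} it is a finite extension of shifts of the objects $p_2^*\cE_j^\vee\otimes p_1^*\cE_{n+1-j}\otimes k[x]$. Hence it is perfect on $M\times M\times\Aff^1$. Let $\cK$ be its direct image under the closed embedding ${\rm id}\times\iota\colon M\times M\times\Aff^1\to Z$. It has bounded coherent cohomology, so it is perfect.

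By Proposition \ref{Collection} the $C$-bimodule $\RG(M,\cE\otimes\cE^\vee)$ is the diagonal bimodule $C$. Therefore
\[
\RG(M,\cV_2\otimes\cE^\vee)\simeq A\otimes_CC\simeq A,\qquad
\RG(M,\cE\otimes\cV_1^\vee)\simeq C\otimes_CA\simeq A,
\]
as an $A$-$C$-bimodule and as a $C$-$A$-bimodule respectively. The direct image of $\cK$ on $M\times M$ is $\cK_0$ with the action of $x$ forgotten. The projection and K\"unneth formulas now give
\[
\br{\cK}\simeq\RG(M,\cV_2\otimes\cE^\vee)\otimes_C\widetilde Q\otimes_C\RG(M,\cE\otimes\cV_1^\vee)\simeq A\otimes_C\widetilde Q\otimes_CA.
\]
By Proposition \ref{Lift} this is $A$.
\end{proof}

\section{Realization by a perfect complex}

\subsection{Cancelling the extra endomorphisms}\label{Cancel}
For $i=1,2$ let
\[
B_i:=\REnd_M(\cV_i)=\RG(M,\cV_i\otimes\cV_i^\vee),
\]
and let $\eta_i\colon A\to B_i$ be the action of $A$. Formula (\ref{Bracket}) shows that $\br{\cN}$ is a $B_2$-$B_1$-bimodule, functorially in $\cN$, and that $A$ acts on it through $\eta_2$ and $\eta_1$. We fix $\cK$ as in Proposition \ref{Diagonal}, write $G:=\br{\cK}$, and fix an isomorphism $u\colon A\to G$ in $D(A^e)$.

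The maps $\eta_i$ need not be quasi-isomorphisms. We are going to construct a kernel $\cF$ such that the cohomology of $\br{\cF}$ is exactly the excess of $H^*(B_2)\oplus H^*(B_1)$ over $H^*(A)$.

\smallskip

Let $r_i\colon Z\to M\times N$ be the projection that omits the $i$-th copy of $M$. We define
\begin{align*}
\cK_2&:=p_2^*\cV_2^\vee\otimes_Ar_2^*r_{2*}(p_2^*\cV_2\otimes\cK),\\
\cK_1&:=r_1^*r_{1*}(\cK\otimes p_1^*\cV_1^\vee)\otimes_Ap_1^*\cV_1.
\end{align*}
The morphisms $r_i$ are smooth and projective, so $r_{i*}$ preserves perfect complexes. As $A$ is smooth, $\cK_1$ and $\cK_2$ are perfect by (F1). The counit $r_i^*r_{i*}\to{\rm id}$, followed by the evaluation $\cV_i^\vee\otimes_A\cV_i\to\cO_M$, gives a morphism $\epsilon_i\colon\cK_i\to\cK$. Put
\[
\cF:=\Fib\big((\epsilon_2,-\epsilon_1)\colon\cK_2\oplus\cK_1\longrightarrow\cK\big)\in\Perf(Z).
\]

To compute $\br{\cK_2}$, notice that $p_1$ factors through $r_2$. By the projection formula
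\[
p_2^*\cV_2\otimes\cK_2\otimes p_1^*\cV_1^\vee\simeq p_2^*(\cV_2\otimes\cV_2^\vee)\otimes_Ar_2^*r_{2*}\big(p_2^*\cV_2\otimes\cK\otimes p_1^*\cV_1^\vee\big).
\]
We apply the K\"unneth formula for the decomposition $(p_2,r_2)\colon Z\cong M\times(M\times N)$, and then argue symmetrically for $\cK_1$. This gives isomorphisms of $B_2$-$B_1$-bimodules
\[
\br{\cK_2}\simeq B_2\otimes_AG,\qquad\br{\cK_1}\simeq G\otimes_AB_1.
\]
In both tensor products $B_2$ acts on the left factor and $B_1$ acts on the right factor. Composition of morphisms is given by the evaluation maps, so $\br{\epsilon_2}$ and $\br{\epsilon_1}$ are the actions of $B_2$ and $B_1$ on $G$. We obtain a distinguished triangle of $B_2$-$B_1$-bimodules
\begin{equation}\label{Triangle}
\br{\cF}\longrightarrow(B_2\otimes_AG)\oplus(G\otimes_AB_1)\longrightarrow G,
\end{equation}
whose second arrow is the difference of the two actions.

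Identifying $A$ with $A\otimes_AA$, we have a morphism $(\eta_2\otimes u,\,u\otimes\eta_1)$ in $D(A^e)$ from $A$ to the middle term of (\ref{Triangle}). Its composite with the second arrow is $u-u=0$. Hence it lifts to a morphism
\[
\varphi\colon A\longrightarrow\br{\cF}\quad\text{in }D(A^e).
\]
We choose one such lift. The images of $1\in H^0(A)$ in $H^0(G)$ and in $H^0\br{\cF}$ will also be denoted by $u$ and $\varphi$.

\begin{proposition}\label{Exact}
Let $\delta(b,c):=b\varphi-\varphi c$. The sequence
\[
0\longrightarrow H^*(A)\xrightarrow{(\eta_2,\eta_1)}H^*(B_2)\oplus H^*(B_1)\xrightarrow{\ \delta\ }H^*\br{\cF}\longrightarrow 0
\]
is exact.
\end{proposition}
\begin{proof}
The class $u$ is a basis of $H^*(G)$ both as a left and as a right $H^*(A)$-module, and $\alpha u=u\alpha$ for all $\alpha\in H^*(A)$. Hence the equations
\[
bu=\lambda(b)u,\qquad uc=u\rho(c)
\]
define linear maps $\lambda\colon H^*(B_2)\to H^*(A)$ and $\rho\colon H^*(B_1)\to H^*(A)$. They satisfy $\lambda\eta_2={\rm id}$ and $\rho\eta_1={\rm id}$. In particular $(\eta_2,\eta_1)$ is injective.

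Since $u\colon A\to G$ is an isomorphism of $A$-bimodules, the map $(b,c)\mapsto(b\otimes u,\,u\otimes c)$ identifies $H^*(B_2)\oplus H^*(B_1)$ with the cohomology of the middle term of (\ref{Triangle}). The second arrow of (\ref{Triangle}) becomes $(b,c)\mapsto(\lambda(b)-\rho(c))u$, which is surjective. Therefore
\[
H^*\br{\cF}=\{(b,c)\mid\lambda(b)=\rho(c)\},
\]
and $\varphi$ is the element $(1\otimes u,\,u\otimes 1)$.

As $H^*\br{\cF}$ is a sub-bimodule of the cohomology of the middle term, we can compute the actions there:
\begin{align*}
b\varphi&=(b\otimes u,\ bu\otimes 1)=\big(b\otimes u,\ u\otimes\eta_1\lambda(b)\big),\\
\varphi c&=(1\otimes uc,\ u\otimes c)=\big(\eta_2\rho(c)\otimes u,\ u\otimes c\big).
\end{align*}
In terms of the identification above this means that
\[
\delta(b,c)=\big(b-\eta_2\rho(c),\ \eta_1\lambda(b)-c\big).
\]

This formula gives $\delta(\eta_2\alpha,\eta_1\alpha)=0$. Conversely, let $\delta(b,c)=0$ and put $\alpha=\rho(c)$. Then $b=\eta_2\alpha$ and $c=\eta_1\lambda(b)=\eta_1\alpha$. So the sequence is exact in the middle.

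Finally, let $(b,c)\in H^*\br{\cF}$ and put $\alpha=\lambda(b)=\rho(c)$. Then $\rho(\eta_1\alpha-c)=0$, and hence $\delta(b,\,\eta_1\alpha-c)=(b,c)$. So $\delta$ is surjective.
\end{proof}

\subsection{Taking the cone}\label{TheCone}
It remains to make $\br{\cF}$ the complex of morphisms between two objects on one variety. The variety $Z$ is open in the smooth projective variety $\ov Z:=M\times M\times\ov N$. Bounded complexes of coherent sheaves extend from open subsets, so $\cF$ is the restriction of a perfect complex on $\ov Z$. Applying Proposition \ref{Push} to this extension, we obtain a tower $\ov Y\to\ov Z$ and a shifted line bundle on $\ov Y$. Let $\pi\colon Y\to Z$ and $\cL$ be their restrictions over $Z$. Then
\[
\pi_*\cL\simeq\cF,\qquad\pi_*(\cL^\vee)\simeq 0.
\]
Since $M$ is a tower over a point, $\ov Y$ is a tower over $\ov N$, and $Y$ is the pre-image of $N$ in it.

Consider the following $\cO$-perfect left $A$-modules on $Y$:
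\[
\cX_1:=\pi^*p_1^*\cV_1,\qquad\cX_2:=\pi^*p_2^*\cV_2\otimes\cL.
\]
By Proposition \ref{Acyclic} the variety $M\times N$ is acyclic, so $p_1^*$ and $p_2^*$ are fully faithful. The functors $\pi^*$ and $-\otimes\cL$ are fully faithful too. Together with the projection formula for $\pi$ this gives
\begin{equation}\label{Homs}
\begin{gathered}
\REnd_Y(\cX_1)\simeq B_1,\qquad\REnd_Y(\cX_2)\simeq B_2,\\
\RHom_Y(\cX_1,\cX_2)\simeq\br{\cF},\qquad\RHom_Y(\cX_2,\cX_1)\simeq 0,
\end{gathered}
\end{equation}
where the third isomorphism is one of $B_2$-$B_1$-bimodules. By (F2) we can view $\varphi$ as a morphism of $A$-modules $\cX_1\to\cX_2$. We define
\[
\cG:=\Cone(\varphi\colon\cX_1\longrightarrow\cX_2).
\]
This is again an $\cO$-perfect left $A$-module on $Y$.

\begin{theorem}\label{Main}
Let $k$ be a field that is not algebraic over a finite field, and let $A$ be a smooth and proper dg algebra over $k$. There are a smooth quasi-projective rational variety $Y$ and a perfect complex $\cG$ on $Y$, such that the dg algebra $\REnd_Y(\cG)$ is quasi-isomorphic to $A$. One can take $Y$ to be an iterated projective bundle over the surface $N$.
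\end{theorem}
\begin{proof}
For $A=0$ there is nothing to prove. Otherwise we take $Y$ and $\cG$ as above. Being a tower over $N$, the variety $Y$ is smooth, quasi-projective and rational. The action of $A$ gives a morphism $A\to\REnd_Y(\cG)$ in the homotopy category of dg algebras, and we have to show that it is bijective on cohomology.

Endomorphisms of a cone are $2\times 2$ matrices. By (\ref{Homs}) the corner corresponding to $\RHom_Y(\cX_2,\cX_1)$ has no cohomology, so the triangular matrices form a quasi-isomorphic subcomplex. Projecting this subcomplex to the diagonal entries, we obtain a distinguished triangle
\[
\REnd_Y(\cG)\longrightarrow B_2\oplus B_1\longrightarrow\br{\cF},
\]
whose second arrow induces $(b,c)\mapsto b\varphi-\varphi c$ on cohomology.

By Proposition \ref{Exact} this map is surjective. Hence $\Ext^*_Y(\cG,\cG)$ maps isomorphically onto $\ker\delta$. Since $\varphi$ is a morphism of $A$-modules, the composite
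\[
H^*(A)\longrightarrow\Ext_Y^*(\cG,\cG)\longrightarrow H^*(B_2)\oplus H^*(B_1)
\]
is $(\eta_2,\eta_1)$. By Proposition \ref{Exact} it is also an isomorphism onto $\ker\delta$. Therefore the first arrow is an isomorphism.
\end{proof}

For unbounded derived categories the same complex gives a realization on a projective variety as well.

\begin{theorem}\label{Embedding}
Let $k$ and $A$ be as in Theorem \ref{Main}. There are a smooth projective rational variety $\ov Y$ with a full exceptional collection, an open subvariety $Y\subset\ov Y$, and fully faithful quasi-functors
\[
\Perf(A)\hookrightarrow D^b(\coh Y),\qquad D(A)\hookrightarrow D(\ov Y),
\]
the second of which preserves arbitrary direct sums.
\end{theorem}
\begin{proof}
By Theorem \ref{Main} and (F4) the functor $-\otimes_A\cG\colon D(A)\to D(Y)$ is fully faithful. It preserves direct sums, and it sends $A$ to $\cG$, hence $\Perf(A)$ to $\Perf(Y)$. The direct image under the open embedding $Y\subset\ov Y$ is fully faithful and preserves direct sums, which gives the second functor. Finally, $\ov Y$ is a tower over a blow-up of $\PP^2$ at $k$-points, so it has a full exceptional collection by the blow-up and projective bundle formulas of \cite{Or92}.
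\end{proof}

\begin{remark}
On varieties of this kind one cannot ask for more. Let $k=\mathbb C$, and let $\Perf(A)$ be the derived category of an elliptic curve. Then $K_0(A)$ is not finitely generated, while $K_0(\ov Y)$ and its quotient $K_0(Y)$ are. Hence $\Perf(A)\hookrightarrow D^b(\coh Y)$ has neither a left nor a right adjoint.

The support of $\cG$ is not proper in this example. Otherwise extension by zero would embed $\Perf(A)$ into $\Perf(\ov Y)$. Being saturated \cite{BVdB}, it would be admissible there, and $K_0(A)$ would be a direct summand of $K_0(\ov Y)$.
\end{remark}

\begin{remark}
The assumption on $k$ was used only in Section \ref{Surface}. Over any field, the proof realizes $A$ on a tower over any smooth quasi-projective acyclic variety that contains a closed copy of $\Aff^1$; one applies Proposition \ref{Push} directly on $Z$. We do not know whether such a variety exists over a finite field.
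\end{remark}

\begin{thebibliography}{BVdB}

\bibitem[BHS]{BHS} H.~Bass, A.~Heller, R.~G.~Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. IH\'ES 22 (1964).

\bibitem[BLS]{BLS} D.~Bergh, V.~A.~Lunts, O.~M.~Schn\"urer, \emph{Geometricity for derived categories of algebraic stacks}, Selecta Math. 22 (2016), 2535--2568.

\bibitem[BVdB]{BVdB} A.~Bondal, M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003), 1--36.

\bibitem[Ef]{Ef} A.~I.~Efimov, \emph{Wall finiteness obstruction for DG categories}, preprint.

\bibitem[Ke]{Ke} B.~Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994), 63--102.

\bibitem[Ma]{Ma} M.~Mather, \emph{Counting homotopy types of manifolds}, Topology 4 (1965), 93--94.

\bibitem[Or92]{Or92} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992), 852--862.

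\bibitem[Or16]{Or16} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016), 59--105; arXiv:1402.7364.

\bibitem[Or18]{Or18} D.~Orlov, \emph{Derived noncommutative schemes, geometric realizations, and finite dimensional algebras}, Russian Math. Surveys 73 (2018); arXiv:1808.02287.

\bibitem[Or20]{Or20} D.~Orlov, \emph{Finite-dimensional differential graded algebras and their geometric realizations}, Adv. Math. 366 (2020); arXiv:1907.08162.

\bibitem[RS]{RS} T.~Raedschelders, G.~Stevenson, \emph{Proper connective differential graded algebras and their geometric realizations}, Eur. J. Math. 8 (2022).

\bibitem[TV]{TV} B.~To\"en, M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 387--444.

\end{thebibliography}

\end{document}
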